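\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{claim*}{Claim}
\newcommand{\C}{\mathfrak{C}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\CC}{\mathrm{CC}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Th}{Th}

\begin{document}

\title{Chain conditions and generic stability in dependent groups}
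\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a dependent theory, all type definable subgroups of a group are generically stable if and only if descending chains of such subgroups have bounded length. For groups of finite dp-rank, chain conditions characterize stability and superstability. We deduce that strongly$^2$ dependent groups are generically stable and that infinite strongly$^2$ dependent fields are algebraically closed. The conjecture of Kaplan and Shelah that strongly$^2$ dependent groups are stable is true in finite dp-rank and false in general.
\end{abstract}
\maketitle

\section{Introduction}

Stability and its relatives impose chain conditions on groups. This paper goes in the opposite direction. We show that in a dependent theory, a chain condition is enough to recover the generic types of stable group theory.

We work in a monster model $\C$ of a complete first order theory $T$. Our reference for dependent (NIP) theories is \cite{Si}. Type definable groups are given by types in finitely many variables over small sets. If $T$ is dependent and $G$ is type definable over $A$, then $G$ has a smallest type definable subgroup of bounded index, $G^{00}$ \cite{Sh876}. It is type definable over $A$ and its index is at most $2^{|T|+|A|}$. We call $G$ \emph{connected} if $G=G^{00}$.

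\begin{defn}
Let $\theta$ be a small cardinal. A type definable group $G$ satisfies $\CC(\theta)$ if there is no descending sequence $\langle G_\alpha\mid\alpha<\theta\rangle$ of type definable subgroups of $G$ in which every index $[G_\alpha:G_{\alpha+1}]$ is unbounded.
\end{defn}

Stable groups satisfy $\CC(|T|^+)$ and superstable groups satisfy $\CC(\omega)$; see \cite{Po}. Kaplan and Shelah found the second condition in a class that also contains unstable theories.

\begin{defn}\label{def:s2}
$T$ is \emph{strongly$^2$ dependent} if one cannot find mutually indiscernible sequences $\langle a_{i,j}\mid j<\omega\rangle$, finite tuples $b_i$ from $\{a_{k,j}\mid k<i,\ j<\omega\}$ and formulas $\varphi_i$, for $i<\omega$, such that
\[\{\varphi_i(x,a_{i,0},b_i)\wedge\neg\varphi_i(x,a_{i,1},b_i)\mid i<\omega\}\]
is consistent. Such theories are dependent.
\end{defn}

\begin{fact}[{\cite[Proposition 2.4 and Corollary 2.6]{KS}}]\label{fact:KS}
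In a strongly$^2$ dependent theory every type definable group satisfies $\CC(\omega)$, and a definable endomorphism of such a group with finite kernel has an image of bounded index.
\end{fact}

This led them to the first of the following conjectures. The second is due to Shelah \cite{Sh863}.

\begin{conjecture}[{\cite[Conjecture 2.15]{KS}}]\label{conj:KS}
If $\Th(G,\cdot)$ is strongly$^2$ dependent, then it is stable.
\end{conjecture}

\begin{conjecture}\label{conj:Sh}
Infinite strongly$^2$ dependent fields are algebraically closed.
\end{conjecture}

How much stability does a chain condition give? We answer this for all dependent theories, using the following notion from \cite[Section 6]{HP}.

\begin{defn}
A global type is \emph{generically stable} if it is definable over, and finitely satisfiable in, some small model. A type definable group $G$ is \emph{generically stable} if some generically stable type concentrates on $G^{00}$ and is invariant under left translation by $G^{00}$.
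\end{defn}

Such a group has finitely satisfiable generics (fsg), and in particular it is definably amenable. Here is our main result.

\begin{thm}\label{thm:main}
Let $G$ be a type definable group in a dependent theory $T$. The following are equivalent:
\begin{enumerate}
\item Every type definable subgroup of $G$ is generically stable.
\item $G$ satisfies $\CC(|T|^+)$.
\item $G$ satisfies $\CC(\theta)$ for some $\theta$.
\end{enumerate}
\end{thm}

No rank or amenability is assumed. It is necessary to mention subgroups in (1): the valuation ring of an algebraically closed valued field is generically stable, and it has chains of every length.

In finite dp-rank the classical chain conditions have full converses.

\begin{thm}\label{thm:dp}
Let $G$ be a definable group of finite dp-rank in a dependent theory $T$, equipped with its induced structure.
\begin{enumerate}
\item $G$ is stable if and only if it satisfies $\CC(|T|^+)$.
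\item $G$ is superstable if and only if it satisfies $\CC(\omega)$.
\end{enumerate}
\end{thm}

These theorems, together with one example, settle both conjectures.

\begin{cor}\label{cor:s2}
Suppose that $T$ is strongly$^2$ dependent.
\begin{enumerate}
\item Every type definable group is generically stable.
\item Every definable group of finite dp-rank is superstable in its induced structure.
\item Every infinite type definable field is algebraically closed.
\end{enumerate}
\end{cor}

\begin{thm}\label{thm:example}
There is a group $G$ such that $\Th(G,\cdot)$ is strongly$^2$ dependent and unstable.
\end{thm}

Let us describe the closest earlier work. The condition $\CC(\omega)$ was used in \cite[Theorem 4.8]{KSW} to show that certain type definable fields are Artin--Schreier closed, and Johnson \cite{Jo22} later removed that hypothesis. Ealy, Krupi\'nski and Pillay \cite{EKP} extended parts of superstable group theory to dependent groups, with a rank and fsg as assumptions. Subgroups of infinitesimals have been obtained from instability in fields of finite dp-rank \cite{Jo21}, and in groups interpretable in various valued fields \cite{HHP}. Theorem \ref{thm:dp} produces such subgroups with no field present. Conjecture \ref{conj:Sh} was known for stable fields \cite{Sh863} and for fields of finite dp-rank \cite{Jo20}. Johnson and Ye \cite{JY} recently proved that infinite fields which are stable and strongly dependent are algebraically closed.

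In Section \ref{sec:measures} we show that under a chain condition, approximate invariance of measures is automatically uniform. In Section \ref{sec:main} we combine this with topological dynamics to prove Theorem \ref{thm:main}. Section \ref{sec:dp} treats finite dp-rank, Section \ref{sec:s2} contains the proof of Corollary \ref{cor:s2}, and Section \ref{sec:example} gives the counterexample.

\section{Stabilizers of measures}\label{sec:measures}

In Sections \ref{sec:measures}--\ref{sec:dp}, $T$ is dependent and $G$ is a group, type definable over a small set $A$. After naming finitely many parameters, its product and inverse are restrictions of $\emptyset$-definable functions.

A \emph{measure} is a finitely additive probability measure on the $\C$-definable sets in a given tuple of variables $x$. For a formula $\varphi(x,y)$ and measures $\mu,\nu$, let
\[\|\mu-\nu\|_\varphi=\sup_e|\mu(\varphi(x,e))-\nu(\varphi(x,e))|.\]
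We write $\Av(a_1,\dots,a_N)$ for the average of the point masses at the $a_i$. The Vapnik--Chervonenkis theorem (see \cite[Chapter 6]{Si}) gives:

\begin{fact}\label{fact:VC}
For every finite set $\Delta$ of formulas $\varphi(x,y)$ and every $\varepsilon>0$ there is $N$ with the following property. For any finitely supported measure $\mu$ there is an $N$-tuple $\bar a$ from its support such that $\|\mu-\Av(\bar a)\|_\varphi\le\varepsilon$ for all $\varphi\in\Delta$.
\end{fact}

\begin{defn}
A measure $\nu$ is \emph{approximable} (on $G$) if for every $\varphi$ and $\varepsilon>0$ there is a measure $\mu$, supported on a finite subset of $G$, with $\|\nu-\mu\|_\varphi\le\varepsilon$.
\end{defn}

These are the generically stable measures of Hrushovski, Pillay and Simon \cite{HPS}, but we only use the definition. Finitely many formulas can be coded by one, so we may approximate for finitely many $\varphi$ at once. The group $G$ acts on approximable measures by $(g\nu)(\varphi(x,e))=\nu(\varphi(g\cdot x,e))$. A definable set of positive measure meets $G$.

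The first two lemmas are variants of standard facts about generically stable measures.

\begin{lem}\label{lem:codes}
There is an $A$-type definable set $E$ of tuples of length $|T|$, called \emph{codes}, and a map $e\mapsto\nu_e$ from $E$ onto the approximable measures, such that for all $\varphi$ and $r$ the conditions
\[\|g\nu_e-\nu_e\|_\varphi\le r\qquad\text{and}\qquad\|g\nu_e-\nu_e\|_\varphi\ge r\]
on $(g,e)\in G\times E$ are type definable over $A$. In particular, $\Stab(\nu_e)$ is type definable over $Ae$.
\end{lem}

\begin{proof}
Let $N(\Delta,n)$ be given by Fact \ref{fact:VC} for $\varepsilon=1/2n$. A code is a family of $N(\Delta,n)$-tuples $\bar a_{\Delta,n}$ from $G$, indexed by finite sets $\Delta$ and $n\ge1$, such that
\[\|\Av(\bar a_{\Delta,n})-\Av(\bar a_{\Delta',n'})\|_\varphi\le 1/n+1/n'\qquad\text{for }\varphi\in\Delta\cap\Delta'.\]
The averages converge to a measure $\nu_e$, and $\|\nu_e-\Av(\bar a_{\Delta,n})\|_\varphi\le1/n$ for $\varphi\in\Delta$. By Fact \ref{fact:VC}, every approximable measure has a code.

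If $\Delta$ contains $\varphi(x,y)$ and $\varphi(w\cdot x,y)$, then $\|g\nu_e-\nu_e\|_\varphi$ is within $2/n$ of $\|g\Av(\bar a_{\Delta,n})-\Av(\bar a_{\Delta,n})\|_\varphi$. The latter is a definable function of $(g,e)$ with finitely many values, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:type}
Suppose that $G$ is connected and $\nu$ is a $G$-invariant approximable measure. Then $\nu$ is a generically stable type, and it is the only $G$-invariant approximable measure.
\end{lem}

\begin{proof}
Fix a definable set $Y$, and let $gY=\{x\mid g^{-1}\cdot x\in Y\}$. Then $d(g,h)=\nu(gY\triangle hY)$ is a left invariant pseudometric on $G$. Approximate $\nu$ on the sets $gY\triangle hY$ within $1/n$, for each $n$. This shows that $H=\{g\in G\mid d(g,1)=0\}$ is a type definable subgroup. It also shows that $d(g,h)=0$ whenever $gY$ and $hY$ agree on the countable union of the supports of the approximations. So $H$ has bounded index, and $H=G$.

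Let $\nu'$ be any $G$-invariant approximable measure, and let $\rho$ be its image under inversion. Then $\rho$ is approximable and right invariant. Choose a finitely supported $\mu$ on $G$ which is within $\varepsilon$ of $\rho$ on all the sets $\{w\mid w\cdot x\in Y\}$. Suppose that $\nu(Y)>0$. As $H=G$, the set of $x\in Y$ such that $wx\in Y$ for all $w$ in the support of $\mu$ has positive $\nu$-measure. So it contains some $x\in G$, and
\[\rho(Y)=\rho\{w\mid wx\in Y\}\ge1-\varepsilon.\]
Thus $\nu(Y)>0$ implies $\rho(Y)=1$. Applying this also to the complement of $Y$, we see that $\nu$ is a type and $\nu=\rho$. The case $\nu'=\nu$ shows that $\nu$ is invariant under inversion, so $\nu'=\nu$ in general.

Finally, approximations within $1/3$ show that $\nu$ is definable over, and finitely satisfiable in, a small model.
\end{proof}

The chain condition enters through the next lemma.

\begin{lem}\label{lem:uniform}
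Suppose that $G$ satisfies $\CC(\theta)$. Let $\Gamma\le G$ be any subgroup, and let $(\mu_i)$ be a net of finitely supported measures on $G$ such that $\|g\mu_i-\mu_i\|_\varphi\to0$ for every $g\in\Gamma$ and every $\varphi$. Then for every $\varphi$,
\[\sup_{g\in\Gamma}\|g\mu_i-\mu_i\|_\varphi\to0.\]
\end{lem}

\begin{proof}
Otherwise there are $\varphi$, $\varepsilon>0$ and, for cofinally many $i$, elements $g_i\in\Gamma$ with $\|g_i\mu_i-\mu_i\|_\varphi\ge\varepsilon$. Given $k$, a finite set $\Delta$ and $\delta>0$, we can choose such indices $i_1,\dots,i_k$ successively so that
\[\|g_{i_l}\mu_{i_m}-\mu_{i_m}\|_\psi\le\delta\qquad\text{for }l<m\text{ and }\psi\in\Delta.\]
Reverse the order of these indices and apply compactness, using Lemma \ref{lem:codes}. For any small cardinal $\lambda$ we get codes $e_\alpha$ and elements $h_\alpha\in G$, for $\alpha<\lambda$, such that $h_\alpha\notin\Stab(\nu_{e_\alpha})$, while $h_\beta\in\Stab(\nu_{e_\alpha})$ for $\alpha<\beta$.

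The groups $K_\beta=G\cap\bigcap_{\alpha<\beta}\Stab(\nu_{e_\alpha})$ are therefore strictly decreasing. Since $K_\beta$ is type definable over a set of size at most $\chi=|A|+|T|+|\beta|$, its type definable subgroups of bounded index have index at most $2^\chi$. So $[K_\beta:K_\gamma]$ is unbounded as soon as $\gamma\ge\beta+(2^\chi)^+$. For large $\lambda$, a subsequence of the $K_\beta$ contradicts $\CC(\theta)$.
\end{proof}

\section{Generic stability}\label{sec:main}

To use Lemma \ref{lem:uniform} we need approximately invariant measures on $G$. We shall see that if there are none, then the positive and negative powers of some element behave differently. That contradicts the same lemma, applied to a cyclic group.

We start with a statement in topological dynamics. Its hypotheses are forms of proximality and tameness (see \cite{Gl76,Gl18}). Its conclusion is a weak version of the contraction behind the theorems of Tits \cite{Ti} and Margulis \cite{Mar}.

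\begin{prop}\label{prop:dyn}
Let a countable group $\Gamma$ act by homeomorphisms on a compact metric space $Z$ with more than one point. Assume:
\begin{itemize}
\item[(P)] Every finite subset of $Z$ can be moved by an element of $\Gamma$ into any given nonempty open set.
\item[(T)] For every sequence $(g_n)$ in $\Gamma$, every $\varepsilon>0$ and every nonempty open $W$, there is a nonempty open $W'\subseteq W$ such that $\diam(g_nW')\le\varepsilon$ for infinitely many $n$.
\end{itemize}
Then there are $y,z,z'\in Z$ with $z\ne z'$, and a sequence $(g_n)$ in $\Gamma$, such that for every $j\ge1$ we have $g_n^{j}y\to z$ and $g_n^{-j}y\to z'$ as $n\to\infty$.
\end{prop}

\begin{proof}
Give the set of nonempty closed subsets of $Z\times Z$ the Hausdorff metric. Let $\Omega$ be the closure in this compact space of the set of graphs of elements of $\Gamma$. For $R\in\Omega$, the set $R(y)=\{w\mid(y,w)\in R\}$ is nonempty. The space $\Omega$ is closed under $R\mapsto R^{-1}$, and $\Gamma$ acts on it on both sides by $(gRh)(y)=gR(hy)$. If the graphs of $g_n$ converge to $R$, then $R(y)$ is the set of limits of sequences $g_ny_n$ with $y_n\to y$, and it contains all accumulation points of such sequences.

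The set $\{(R,y)\mid\diam R(y)<\varepsilon\}$ is open in $\Omega\times Z$. Its fibre
\[U_\varepsilon(R)=\{y\mid\diam R(y)<\varepsilon\}\]
is dense in $Z$ for every $R$. Indeed, it contains the sets $W'$ given by (T) for $\varepsilon/2$ and a sequence whose graphs converge to $R$.

Fix a minimal nonempty closed subset $\Omega_0\subseteq\Omega$ invariant under both actions.

\begin{claim*}
For each $R\in\Omega_0$ there is a unique point $z(R)$ lying in $R(y)$ for all $y$. The map $R\mapsto z(R)$ is continuous, and $z(gRh)=gz(R)$.
\end{claim*}

The set of $R\in\Omega_0$ containing some $Z\times\{z\}$ is closed and invariant, so for existence it suffices to show that it is nonempty. Take $R\in\Omega_0$, a dense sequence $(y_i)$ in $Z$, points $w_i\in R(y_i)$, and any $z\in Z$. By (P) there are $h_n\in\Gamma$ with $h_nw_i\to z$ for each $i$. Any accumulation point of $(h_nR)$ contains $Z\times\{z\}$. Uniqueness holds because every $U_\varepsilon(R)$ is nonempty. The map has a closed graph, so it is continuous, and the last assertion is clear.

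\begin{claim*}
For every $\varepsilon>0$, the open set $\{R\in\Omega_0\mid z(R)\in U_\varepsilon(R)\}$ is dense in $\Omega_0$.
\end{claim*}

Let $O\subseteq\Omega_0$ be open and nonempty. Choose a minimal nonempty closed subset $\Omega_1\subseteq\Omega_0$ invariant under the right action. Its left translates have the same property, and their union is dense in $\Omega_0$. So we may assume that $\Omega_1$ meets $O$. By minimality and compactness, there is a finite $F\subseteq\Gamma$ such that every element of $\Omega_1$ is moved into $O$ by right multiplication by some $f\in F$.

Fix $R\in\Omega_1$ and put $z=z(R)$. By (P), there is $h$ with $hFz\subseteq U_\varepsilon(R)$. Choose $f\in F$ with $R'=Rhf\in O$. Then $z(R')=z$, and $R'(z)=R(hfz)$ has diameter less than $\varepsilon$. This proves the claim.

\medskip
Both claims also apply to the minimal set $\Omega_0^{-1}$. Put $z'(R)=z(R^{-1})$. Multiplying $R$ on the left does not change $z'(R)$, so by (P) the open set $\{R\in\Omega_0\mid z(R)\ne z'(R)\}$ is nonempty. By the Baire category theorem it contains some $R$ such that, with $z=z(R)$ and $z'=z'(R)$,
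\[R(z)=\{z\}\qquad\text{and}\qquad R^{-1}(z')=\{z'\}.\]
Applying the Baire category theorem in $Z$, we find $y$ such that $R(y)$ and $R^{-1}(y)$ are singletons. They must be $\{z\}$ and $\{z'\}$.

Let the graphs of $g_n$ converge to $R$. Then $g_ny\to z$, and $y_n\to z$ implies $g_ny_n\to z$. By induction, $g_n^jy\to z$ for all $j\ge1$. The same argument applies to $g_n^{-1}$ and $z'$.
\end{proof}

The next proposition holds for any type definable group in a dependent theory. Its proof begins with a version of Day's convexity argument \cite{Day}.

\begin{prop}\label{prop:dichotomy}
At least one of the following holds.
\begin{enumerate}
\item[(a)] For every finite $F\subseteq G$, formula $\varphi$ and $\varepsilon>0$, there is a finitely supported measure $\mu$ on $G$ with $\|g\mu-\mu\|_\varphi\le\varepsilon$ for all $g\in F$.
\item[(b)] There are $g\in G$, a formula $\psi$ and $\eta>0$ such that for all $m\ge1$,
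\[\|\Av(g,g^2,\dots,g^m)-\Av(g^{-1},g^{-2},\dots,g^{-m})\|_\psi\ge\eta.\]
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that (a) fails for $F,\varphi,\varepsilon$. We may assume that the instances of $\varphi$ are closed under negation. Let $\Gamma=\langle F\rangle$ and $\psi(x;u,v,y)=\varphi(u\cdot x\cdot v,y)$. Let $\mathcal{C}\subseteq[0,1]^\Gamma$ be the closed convex hull, in the product topology, of the indicator functions of the sets $\psi(\Gamma;u,v,e)$, where $u,v\in\Gamma$ and $e$ is arbitrary. This is a compact metrizable set, invariant under left and right translations.

\smallskip
\emph{An affine action without a fixed point.} For $f=(f_g)_{g\in F}\in\mathcal{C}^F$ and $x\in\Gamma$, put
\[D_f(x)=\sum_{g\in F}\bigl(f_g(gx)-f_g(x)\bigr).\]
By the failure of (a), for every finitely supported $\mu$ on $\Gamma$ there is $f$ with $\int D_f\,d\mu\ge\varepsilon$. By the minimax theorem, for every finite subset of $\Gamma$ there is $f$ with $D_f\ge\varepsilon$ on that subset. So the compact convex set
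\[Q_0=\{f\in\mathcal{C}^F\mid D_f(x)\ge\varepsilon\text{ for all }x\in\Gamma\}\]
is nonempty. The group $\Gamma$ acts affinely on it by $(\gamma f)_g(x)=f_g(x\gamma)$. There is no fixed point, since a fixed point would consist of constant functions and satisfy $D_f=0$.

Let $Q\subseteq Q_0$ be a minimal nonempty closed convex invariant set, and let $Z$ be the closure of its set of extreme points. Then $Z$ is invariant and has more than one point. We check the hypotheses of Proposition \ref{prop:dyn}.

\smallskip
\emph{Condition (P).} Let $q_1,\dots,q_k\in Z$ have average $q$, and let $z$ be an extreme point of $Q$. The closed convex hull of $\Gamma q$ is $Q$. By Milman's converse to the Krein--Milman theorem, $\gamma_nq\to z$ for some sequence $(\gamma_n)$. Along a subsequence each $\gamma_nq_i$ converges, and every limit is $z$ because $z$ is extreme. The extreme points are dense in $Z$, so (P) follows.

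\smallskip
\emph{Condition (T).} Fix a sequence $(\gamma_n)$, a nonempty open $W\subseteq Z$, a coordinate $(g,x)\in F\times\Gamma$, and reals $r<s$. Write $h_n(q)=(\gamma_nq)_g(x)=q_g(x\gamma_n)$. It suffices to find a nonempty open $W'\subseteq W$ and infinitely many $n$ such that $h_n$ does not take on $W'$ both a value below $r$ and a value above $s$. Indeed, (T) then follows by repeating this for finitely many coordinates and pairs $(r,s)$, each time shrinking the open set and passing to a subsequence.

Suppose there is no such $W'$. Then we can choose $n_1,n_2,\dots$ inductively so that, for each $k$, all $2^k$ ways of prescribing $h_{n_i}<r$ or $h_{n_i}>s$ for $i\le k$ define nonempty open subsets of $W$. So for every $S\subseteq\{1,\dots,k\}$, some member of $\mathcal{C}$ is above $s$ at $x\gamma_{n_i}$ for $i\in S$, and below $r$ there for $i\notin S$. We may take this member to be a finite convex combination of indicator functions.

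Apply Fact \ref{fact:VC} to $\psi$, with the roles of its object and parameter variables exchanged. It gives $N$, independent of $k$ and $S$, such that the convex combination is uniformly within $(s-r)/2$ of an average of $N$ indicator functions of instances of $\psi$. The formula saying that more than $N(r+s)/2$ of $\psi(x,e_1),\dots,\psi(x,e_N)$ hold then shatters $k$ points, for every $k$. This contradicts dependence.

\smallskip
Now take $y,z,z'$ and $(\gamma_n)$ from Proposition \ref{prop:dyn}. Choose a coordinate with $|z_g(x)-z'_g(x)|=2\eta>0$. The function $h(w)=y_g(xw)$ belongs to $\mathcal{C}$. For each $j\ge1$ we have $h(\gamma_n^j)\to z_g(x)$ and $h(\gamma_n^{-j})\to z'_g(x)$. Hence for each $m$, the inequality in (b) holds for $\gamma_n$ when $n$ is large. Each of these inequalities is a first order condition on the group element, so (b) follows by compactness.
\end{proof}

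\begin{thm}\label{thm:connected}
If $G$ is connected and satisfies $\CC(\theta)$, then it has a unique invariant approximable measure, and this measure is a generically stable type.
\end{thm}

\begin{proof}
For $g\in G$, the measures $\mu_m=\Av(g,\dots,g^m)$ satisfy the hypothesis of Lemma \ref{lem:uniform} with $\Gamma=\langle g\rangle$. Hence $\|g^{-m-1}\mu_m-\mu_m\|_\psi\to0$ for every $\psi$. Since $g^{-m-1}\mu_m=\Av(g^{-1},\dots,g^{-m})$, alternative (b) of Proposition \ref{prop:dichotomy} is impossible.

So (a) holds, and it gives a net $(\mu_i)$ satisfying the hypothesis of Lemma \ref{lem:uniform} with $\Gamma=G$. Therefore
\[\delta_i(\varphi):=\sup_{g\in G}\|g\mu_i-\mu_i\|_\varphi\to0\qquad\text{for every }\varphi.\]
Let $\varphi^-(x,y)=\varphi(x^{-1},y)$. Choose $a$ and $b$ independently at random according to $\mu_i$ and $\mu_j$. Conditioning on $a$, the probability of $\varphi(a^{-1}b,e)$ is within $\delta_j(\varphi)$ of $\mu_j(\varphi(x,e))$. Conditioning on $b$, it is within $\delta_i(\varphi^-)$ of $\mu_i(\varphi^-(x,e))$. It follows that
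\[\|\mu_j-\mu_k\|_\varphi\le\delta_j(\varphi)+\delta_k(\varphi)+2\delta_i(\varphi^-)\]
for all $i,j,k$. So the net is Cauchy for every $\|\cdot\|_\varphi$. Its limit is approximable and $G$-invariant, and Lemma \ref{lem:type} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (2) implies (3). If (3) holds and $H\le G$ is type definable, then Theorem \ref{thm:connected} applies to $H^{00}$. This gives (1).

Assume (1). Let $\langle G_\alpha\mid\alpha<|T|^+\rangle$ be a descending sequence of type definable subgroups, and let $K$ be its intersection. Let $p$ witness that $K$ is generically stable. It is definable over some model $M$ of size at most $|T|$.

If $\sigma$ is an automorphism over $M$, then $p$ concentrates on $\sigma(K^{00})$. Every $g\in K^{00}$ can be written as $(ga)a^{-1}$, where $a$ and $ga$ realize $p$ over the parameters of both groups. So $K^{00}\subseteq\sigma(K^{00})$. Hence $K^{00}$ is $M$-invariant, and so it is defined by a partial type $\pi$ over $M$. We take $\pi$ closed under conjunction.

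For each $\varphi\in\pi$, finitely many left translates of $\varphi$ by elements of $K$ cover $K$. By compactness they cover some $G_\alpha$. Since $|\pi|\le|T|$, one $\alpha<|T|^+$ works for all $\varphi\in\pi$. If two elements of $G_\alpha$ lie in a common translate of $\varphi$ for every $\varphi\in\pi$, then by compactness they lie in the same coset of $K^{00}$. Thus $[G_\alpha:K^{00}]\le2^{|T|}$, and $[G_\alpha:G_{\alpha+1}]$ is bounded. This proves (2).
\end{proof}

\begin{rem}
Generically stable types in distal theories are realized (see \cite[Chapter 9]{Si}). So every infinite type definable group in a distal theory has descending chains of type definable subgroups of every length.
\end{rem}

\section{Groups of finite dp-rank}\label{sec:dp}

A \emph{row} is a sequence $I$ of finite tuples indexed by $\Qq$. A tuple $c$ \emph{cuts} $I$ over $B$ if $I$ is indiscernible over $B$ but not over $Bc$. Recall that the dp-rank of $G$ bounds the number of rows that are mutually indiscernible over a set $B\supseteq A$ and are all cut over $B$ by one element of $G$.

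The first lemma is the inductive step in the proof of subadditivity of dp-rank by Kaplan, Onshuus and Usvyatsov \cite{KOU}. We include a proof because we need to know the base set.

\begin{lem}\label{lem:KOU}
Let $\RR$ be a finite family of rows, mutually indiscernible over $B$, and let $z$ be a tuple. There are $\EE\subseteq\RR$ and $n<\omega$ such that:
\begin{enumerate}
\item $\EE$ is mutually indiscernible over $Bz$.
\item The initial segments $I^{<n}$, for $I\in\RR\setminus\EE$, are mutually indiscernible over
\[B'=B\cup\bigcup\EE\cup\bigcup_{J\in\RR}J^{>n},\]
and $z$ cuts each of them over $B'$.
\end{enumerate}
\end{lem}

\begin{proof}
The mutual indiscernibility in (2) is automatic. We use induction on $|\RR|$. Suppose that $\EE=\emptyset$ works for no $n$. Then there is $I\in\RR$ such that, for infinitely many $n$, the segment $I^{<n}$ is indiscernible over $Bz\cup\bigcup_JJ^{>n}$.

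Apply the induction hypothesis to $\RR\setminus\{I\}$ over $BI$, obtaining $\EE'$, and let $\EE=\EE'\cup\{I\}$. Only the indiscernibility of $I$ over $Bz\cup\bigcup\EE'$ needs checking. Since $\EE'$ is mutually indiscernible over $BIz$, any finite tuple from its rows can be moved beyond any $n$ without changing its type over $BIz$. The choice of $I$ now gives the result.
\end{proof}

Fix $\kappa\in\{\omega,|T|^+\}$.

\begin{defn}
A \emph{tower} of width $d$ on a type definable set $X$ consists of:
\begin{itemize}
\item an element $c\in X$;
\item an increasing sequence of small sets $\langle B_m\mid m<\kappa\rangle$, with $X$ type definable over $B_0$;
\item for each \emph{level} $m<\kappa$, a family of $d$ rows contained in $B_{m+1}$, mutually indiscernible over $B_m$, and each cut by $c$ over $B_m$.
\end{itemize}
Let $w(X)$ be the supremum of the widths of towers on $X$.

For $X\subseteq G$, a tower \emph{uses} the formulas $\langle\varphi_m\mid m<\kappa\rangle$ if for every row $I$ of level $m$ there is $v\in G\cap\dcl(B_m)$ with
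\[\models\varphi_m(cv,I(0))\wedge\neg\varphi_m(cv,I(1)).\]
\end{defn}

Any $\kappa$ levels of a tower form a tower. Any tower on $X\subseteq G$ can be modified to use some sequence of formulas, with $v=1$, as follows. Suppose that $c$ cuts $I$ over $B_m$. Changing one index at a time, we find an open interval $J$ and two terms of $I|_J$ with different types over $B_m\cup I|_{\Qq\setminus J}\cup\{c\}$. Replace $I$ by $I|_J$, reindexed so that these terms have indices $0$ and $1$. Add the rest of $I$ to $B_m$, and append the parameters of a distinguishing formula to every term of the row. Finally, code the $d$ formulas of each level by a single formula.

\begin{lem}\label{lem:towers}
\begin{enumerate}
\item Given a tower and a small set $C$, some conjugate of the tower over $B_0$ remains a tower when $C$ is added to all the sets $B_m$.
\item Suppose that $X\subseteq G$ has a tower of width $d$ using $\langle\varphi_m\rangle$. Then so does every type definable subset of $G$ containing a right translate of $X$. If $X$ is a subgroup, then so does $X^{00}$.
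\item $w(X\times Y)\le w(X)+w(Y)$ when the right side is finite.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We move $C$ instead, extending $\tp(C/B_0)$ successively to the sets $B_m$. By Ramsey's theorem and compactness, any type over $B_m$ has a realization over which, together with $B_m$, the rows of level $m$ remain mutually indiscernible. We use the type of this realization over $B_{m+1}$.

(2) By (1), we may put in $B_0$ the translating element and the parameters of the larger set, or representatives of all cosets of $X^{00}$ in $X$. A right translation of $c$ can then be absorbed into the elements $v$.

(3) Take a tower of width $k$ for $(x,y)$. By (1) we may assume that $X$ and $Y$ are type definable over $B_0$. Apply Lemma \ref{lem:KOU} at each level with $z=x$. If more than $w(X)$ rows lay outside $\EE$ at $\kappa$ levels, we would get a tower of width $w(X)+1$ on $X$. So at $\kappa$ levels, $k-w(X)$ rows are mutually indiscernible over $B_mx$. These form a tower for $y$ over the sets $B_mx$.
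\end{proof}

We need a version of (3) in which the exceptional levels do not depend on the number of factors. For a sequence $(z_t)$ and a set of indices $F$, write $z_F=\{z_t\mid t\in F\}$.

\begin{lem}\label{lem:count}
Let $\langle B_m\mid m<\kappa\rangle$ be increasing, and let $\RR_m$ be a family of rows contained in $B_{m+1}$ and mutually indiscernible over $B_m$. Let $X$ be type definable over $B_0$, with $w(X)\le k<\omega$. Let $\langle z_t\mid t\in\Qq\rangle$ be a sequence in $X$. Suppose that every order automorphism of $\Qq$ is induced on this sequence by an automorphism of $\C$ preserving each $B_m$ and each $\RR_m$ setwise. Then for all but fewer than $\kappa$ levels $m$:
\begin{itemize}
\item[$(\star)$] For every finite $F\subseteq\Qq$, one can remove at most $k|F|$ rows from any finite subfamily of $\RR_m$ so that the rest are mutually indiscernible over $B_mz_F$.
\end{itemize}
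\end{lem}

\begin{proof}
Suppose that $(\star)$ fails at $\kappa$ levels. At such a level, whether it fails for $F$ depends only on $|F|$. Let $n_m\ge1$ be the least size for which it fails. Restrict to $\kappa$ levels along which $n_m$ is nondecreasing, and put $F_m=\{1,\dots,n_m-1\}$.

Take a finite family witnessing the failure for $F_m\cup\{0\}$. Remove at most $k(n_m-1)$ rows to make it mutually indiscernible over $B_mz_{F_m}$. Now apply Lemma \ref{lem:KOU} with $z=z_0$. More than $k$ rows must lie outside $\EE$. So there is a set $B'_m$ with
\[B_mz_{F_m}\subseteq B'_m\subseteq B_{m+1}z_{F_m},\]
and there are $k+1$ rows in $B_{m+1}$, mutually indiscernible over $B'_m$ and each cut by $z_0$ over $B'_m$. Since the sets $F_m$ increase, this is a tower of width $k+1$ on $X$, a contradiction.
\end{proof}

\begin{prop}\label{prop:descent}
Let $H\le G$ be a connected type definable subgroup with $1\le w(H)=d<\omega$. Suppose that a tower of width $d$ on $H$ uses $\langle\varphi_m\rangle$. Then some proper type definable subgroup of $H$ has a tower of width $d$ using a subsequence of $\langle\varphi_m\rangle$.
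\end{prop}

\begin{proof}
Let $c$ and $\langle B_m\rangle$ belong to the given tower. By a \emph{copy} we mean a conjugate over $B_1$ of $c$ together with all sets and rows of levels $m\ge1$.

We first construct $\omega$ copies such that, for each $m\ge1$, the rows of level $m$ of all the copies are mutually indiscernible over the union $B_m^*$ of the copies of $B_m$. Proceed level by level. Having chosen the copies of $B_m$, choose rows of level $m$ for each copy, and extract from them a mutually indiscernible family over $B_m^*$. This does not change the type of the rows of any one copy over its own set $B_m$. Choose the copies of $c$ at the end.

Now extract a $B_1$-indiscernible sequence of copies with the same property. Index it by $\Qq\times\{0,1\}$, ordered lexicographically, followed by one more index $*$. We keep the notation $B_m^*$. Write $a_{t,i}$ and $b$ for the copies of $c$ with indices $(t,i)$ and $*$. Put
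\[z_t=(a_{t,0},\,b^{-1}a_{t,1})\in H^2,\]
and let $Y$ be the set of realizations of $\tp(b/B_1z_\Qq)$.

\begin{claim*}
$Y$ has a tower of width $d$ using a subsequence of $\langle\varphi_m\rangle$.
\end{claim*}

By Lemma \ref{lem:towers}, $w(H^2)\le2d$. So Lemma \ref{lem:count} applies with $k=2d$ to the sets $B_m^*$ and the rows of all copies. Consider a level $m$ satisfying $(\star)$, and a finite $F\subseteq\Qq$. The copies indexed by $(F\times\{0,1\})\cup\{*\}$ have $(2|F|+1)d$ rows at this level. Hence some $d$ of these rows are mutually indiscernible over $B_m^*z_F$.

None of them belongs to a copy $(t,0)$, since $a_{t,0}$ cuts the rows of that copy. As $a_{t,1}=b\cdot(b^{-1}a_{t,1})$, each of the $d$ rows $I$ satisfies
\[\varphi_m(bv,I(0))\wedge\neg\varphi_m(bv,I(1))\]
for some $v\in G\cap\dcl(B_m^*z_F)$. Rows and elements $v$ obtained in this way at lower levels also lie in $\dcl(B_m^*z_F)$.

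By compactness, we can find $d$ rows, and elements $v\in G$ satisfying the displayed formula, at all levels with $(\star)$ simultaneously, with the following property. The rows of each level are mutually indiscernible over $B_1z_\Qq$, the rows of lower levels, and the elements $v$ of that level and lower levels. This is the required tower.

\medskip
Let $\nu$ be the average of $\langle a_{t,1}\mid0<t<1\rangle$. That is, by dependence a formula $\varphi(x,e)$ holds on a union of boundedly many convex sets of indices, and its measure is the sum of their lengths. The averages over equally spaced indices show that $\nu$ is approximable on $H$. Let $H'$ be its stabilizer in $H$, which is type definable by Lemma \ref{lem:codes}.

Two sequences that interleave to form an indiscernible sequence have the same average, again by finite alternation. For $b'\in Y$ we have
\[\langle a_{t,0},\,b'b^{-1}a_{t,1}\mid t\in\Qq\rangle\equiv_{B_1}\langle a_{t,0},\,a_{t,1}\mid t\in\Qq\rangle.\]
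So both $b'b^{-1}\nu$ and $\nu$ are equal to the average of $\langle a_{t,0}\mid0<t<1\rangle$. Thus $Yb^{-1}\subseteq H'$, and Lemma \ref{lem:towers}(2) gives the desired tower on $H'$.

Suppose that $H'=H$. By Lemma \ref{lem:type}, $\nu$ is a type and is the unique invariant approximable measure on $H$. It is therefore invariant under automorphisms over $B_0$. Its restriction to $B_1$ is $\tp(c/B_1)$. But then the original rows of level $0$, which lie in $B_1$, are indiscernible over $B_0c$. This is a contradiction.
\end{proof}

\begin{cor}\label{cor:chain}
If $G$ has finite dp-rank and $w(G)\ge1$, then $G$ does not satisfy $\CC(\kappa)$.
\end{cor}

\begin{proof}
We have $w(H)\le w(G)<\omega$ for every type definable $H\le G$. We construct a strictly descending sequence of $\kappa$ connected subgroups. Its successive indices are then unbounded.

If $\kappa=\omega$, start with $G^{00}$. At each step apply Proposition \ref{prop:descent} to a tower of maximal width, and take the connected component.

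If $\kappa=|T|^+$, let $d=w(G)$. After discarding levels, some tower of width $d$ on $G$ uses a constant sequence of formulas $\varphi$. We arrange that every subgroup in the sequence has a tower of width $d$ using $\varphi$. Successor steps are as before. At a limit step, Lemma \ref{lem:towers}(1) gives such a tower on each earlier subgroup, over a set containing the parameters of all of them. The conditions on $c$, the rows and the elements $v$ are type definable. By compactness, the intersection has such a tower too, and we take its connected component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dp}]
Name the parameters defining $G$. Indiscernibility in the induced structure is then the same as indiscernibility in $\C$.

Suppose that $G$ is unstable, and let $\kappa=|T|^+$. Consider the linear order consisting of $\kappa$ consecutive copies of $\Qq$, a point $o$, and $\kappa$ copies of $\Qq$ in reverse order. There is an indiscernible sequence $(a_s,e_s)$ on this order, with $a_s\in G$, and a formula such that $\varphi(a_s,e_t)$ holds exactly when $s<t$. As the row of level $m$ take the $e_t$ from the $m$-th copy of $\Qq$ on the left, followed by those from the $m$-th copy on the right. This row is indiscernible over the earlier rows, and $a_o$ cuts it. So $w(G)\ge1$, and $\CC(|T|^+)$ fails by Corollary \ref{cor:chain}. Then $\CC(\omega)$ fails too.

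Suppose that $G$ is stable but not superstable, and let $\kappa=\omega$. Work in the induced structure, and take $c\in G$ and $B_0$ with $U(c/B_0)=\infty$. Given $B_m$ with $U(c/B_m)=\infty$, choose $e$ such that $\tp(c/B_me)$ has rank $\infty$ and contains a formula $\varphi(x,e)$ dividing over $B_m$. Choose a row $I$ through $e$ which witnesses this dividing and is independent from $c$ over $B_me$. Then $c$ cuts $I$ over $B_m$, and $U(c/B_mI)=\infty$. Put $B_{m+1}=B_mI$. We obtain a tower, so $\CC(\omega)$ fails.

Conversely, suppose that the induced structure is stable. Every indiscernible sequence of tuples from $G$ is then an indiscernible set. As $T$ is dependent, no formula $\varphi(x,y)$ with $x$ ranging over a power of $G$ has the order property, so $G$ is stably embedded. The classical chain conditions for stable and superstable groups \cite{Po} now give the remaining implications.
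\end{proof}

\section{Strongly$^2$ dependent theories}\label{sec:s2}

\begin{proof}[Proof of Corollary \ref{cor:s2}]
By Fact \ref{fact:KS}, all type definable groups satisfy $\CC(\omega)$. So (1) and (2) follow from Theorems \ref{thm:main} and \ref{thm:dp}.

For (3) we follow Macintyre's argument \cite{Mac}. Let $K$ be an infinite type definable field. The connected component of $(K,+)$ is a nonzero ideal, so $(K,+)$ is connected. Let $p$ be the type given by Theorem \ref{thm:connected}. It concentrates on $K^\times$, and by uniqueness it is invariant under multiplication by $K^\times$. A global type concentrates on one coset of $(K^\times)^{00}$, so $K^\times$ is connected as well.

By Fact \ref{fact:KS}, all the maps $x\mapsto x^n$ are onto. In characteristic $\ell>0$, so is $x\mapsto x^\ell-x$. The same holds in every finite extension of $K$, since these extensions are type definable. In particular $K$ is perfect.

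If $K$ is not algebraically closed, let $q$ be the least prime such that some finite extension $L$ of $K$ has a cyclic extension of degree $q$. If $q$ is the characteristic, this contradicts Artin--Schreier theory. Otherwise $L$ contains the $q$-th roots of unity, by minimality of $q$, and we contradict Kummer theory.
\end{proof}

\section{A counterexample}\label{sec:example}

We prove Theorem \ref{thm:example} using Mekler's construction \cite{Me}. A graph is \emph{nice} if it has at least two vertices, has no cycles of length $3$ or $4$, and for all distinct vertices $a,b$ some third vertex is adjacent to $a$ but not to $b$. Fix an odd prime $p$. For a nice graph $C$, let $G(C)$ be the nilpotent group of class $2$ and exponent $p$ freely generated by the vertices, subject to the relations that adjacent vertices commute.

We use the following description, due to Mekler and Hodges and refined by Chernikov and Hempel. What we call a frame is a transversal together with a basis of a central complement.

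\begin{fact}[{\cite[Section 2]{CH}, in particular Lemma 2.14 and Proposition 2.18}]\label{fact:Mekler}
Let $C$ be an infinite nice graph and let $\mathbf{G}$ be the monster model of $\Th(G(C))$. Then $\mathbf{G}$ interprets a model $\mathbf{C}$ of $\Th(C)$ without parameters. There are generating sets of $\mathbf{G}$, called \emph{frames}, with the following properties.
\begin{enumerate}
\item A frame is divided into four parts $X^\nu,X^p,X^\iota,H$ by $\emptyset$-definable conditions. A $\emptyset$-definable function assigns a vertex of $\mathbf{C}$ to each element of $X^\nu\cup X^p$ (for $X^p$ this is its handle).
\item The condition that a small tuple is contained in some frame, with its entries in prescribed parts, is type definable.
\item A bijection between small subsets of a frame is elementary if it preserves the parts and preserves the type in $\mathbf{C}$ of the tuple of associated vertices.
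\end{enumerate}
\end{fact}

Define $C$ as follows. Start with the set of vertices $\Qq$. For every pair $x<y$, add four new vertices $v_1,v_2,v_3,v_4$, the edges of the pentagon $x,v_1,v_2,v_3,v_4$, and an edge from $v_3$ to $y$. All degrees are at least $2$ and all cycles have length at least $5$, so $C$ is nice.

The set $\Qq$ consists of the vertices of degree greater than $3$. For $x,y\in\Qq$, we have $x<y$ exactly when some vertex of degree $3$ is adjacent to $y$ and at distance $2$ from $x$. So $G(C)$ interprets a dense linear order and is unstable.

Each added vertex definably determines its \emph{label} in $\{1,2,3,4\}$ and its two \emph{points} $x<y$, and it is determined by them. Give a vertex in $\Qq$ the label $0$, and let it be its own point. These definitions make sense in $\mathbf{C}$. By quantifier elimination for dense linear orders, the type of a tuple of vertices is determined by its labels and the order type of its points. Assign to an element of a frame the label and points of its vertex, if it has one. Fact \ref{fact:Mekler}(3) now gives:
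\begin{itemize}
\item[$(\dagger)$] The type of a tuple from a frame is determined by the parts and labels of its entries, the equalities between them, and the order type of their points.
\end{itemize}

\begin{prop}
$\Th(G(C))$ is strongly$^2$ dependent.
\end{prop}

\begin{proof}
Suppose that $a_{i,j}$, $b_i$ and $\varphi_i$ are as in Definition \ref{def:s2}. Extend each sequence to length $\omega_1$, and express each $a_{i,j}$ by group terms in a finite tuple from a fixed frame. After thinning the sequences, the terms and the parts of the entries depend only on $i$. Extract mutually indiscernible sequences from the representing tuples. By Fact \ref{fact:Mekler}(2), they still lie in a frame. The terms applied to them give an array of the original type. So, absorbing the terms into the formulas, we may assume that the $a_{i,j}$ themselves are tuples from one frame.

A realization of the consistent set in Definition \ref{def:s2} is given by terms in a finite tuple $\bar z$ from this frame. Say that $\bar z$ \emph{meets} the $i$-th sequence if one of the following holds:
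\begin{itemize}
\item Two corresponding entries of $a_{i,0}$ and $a_{i,1}$ are distinct, and one of them occurs in $\bar z$.
\item Two corresponding points of $a_{i,0}$ and $a_{i,1}$ are distinct, and a point of $\bar z$ lies in the closed interval between them.
\end{itemize}
By mutual indiscernibility, such entries from different sequences are distinct, and such intervals from different sequences are disjoint. So $\bar z$ meets only finitely many sequences.

Choose an $i$ for which $\bar z$ does not meet the $i$-th sequence. We have $a_{i,0}b_i\equiv a_{i,1}b_i$ by mutual indiscernibility. The entries and points of $\bar z$ compare in the same way with those of $a_{i,0}$ as with those of $a_{i,1}$. By $(\dagger)$, $a_{i,0}b_i\bar z\equiv a_{i,1}b_i\bar z$. This contradicts the choice of $\bar z$.
\end{proof}

This proves Theorem \ref{thm:example}. By Corollary \ref{cor:s2}, the group $G(C)$ is generically stable and has infinite dp-rank. So the assumption on dp-rank in Theorem \ref{thm:dp} cannot be dropped, even for pure groups.

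Since our example is nilpotent, one case of Conjecture \ref{conj:KS} remains natural.

\begin{question}
If $G$ is simple and $\Th(G,\cdot)$ is strongly$^2$ dependent, is it stable?
\end{question}

\end{document}
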